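\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Av{{\mathbf E}}
\newcommand\re{\operatorname{Re}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cZ{{\mathcal Z}}
\def\eps{\varepsilon}

\begin{document}
\title[Density of the leaves of the characteristic foliation]{Density of the leaves of the characteristic foliation on divisors of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample line bundle on a projective holomorphic symplectic manifold of dimension at least four. We show that on most divisors $D\in |L^k|$, for $k$ large, every leaf of the characteristic foliation is dense in the classical topology, and the Liouville measure is the only invariant transverse measure up to a constant. Both properties survive small deformations. In particular, a very general divisor of large degree contains no proper invariant subvariety.

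What was known, by a theorem of Abugaliev for hyperk\"ahler manifolds, is that a very general leaf is Zariski dense. Our proof combines a local piece of holonomy which is robustly minimal with a percolation argument which forces every leaf to pass through such a piece.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\sigma)$ be a connected projective holomorphic symplectic manifold of dimension $2n\geq 4$, and let $D\subset X$ be a smooth divisor. The kernel of $\sigma|_D$ is a non-singular foliation by curves $\cF$, the {\it characteristic foliation}. Its holonomy preserves $\sigma$, and hence the {\it Liouville measure} $(\sigma\wedge\bar\sigma)^{n-1}$ on transversals. We call $\cF$ {\it minimal} if every leaf is dense in $D$ for the classical topology. We call it {\it uniquely ergodic} if every locally finite, holonomy invariant transverse measure is a multiple of the Liouville measure. In that case every measurable union of leaves has zero or full volume.

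How large are the leaves? Hwang and Viehweg \cite{HV} showed that they cannot all be compact when $D$ is of general type. Amerik and Campana \cite{AC} extended this to all non-uniruled $D$ in an irreducible hyperk\"ahler manifold. For such manifolds, Campana conjectured that the Zariski closure of a very general leaf has dimension $1$, $n$ or $2n-1$, according as the Beauville--Bogomolov square of $D$ is negative, zero or positive. After the work of Amerik and Guseva \cite{AG} on fourfolds, Abugaliev \cite{Ab1}, \cite{Ab2} proved this, using in the isotropic case the Lagrangian conjecture (for which see now \cite{EM}). A survey is given in \cite{AH}. Thus a very general leaf on an ample divisor is Zariski dense. These results do not describe the closure of any leaf in the classical topology, and they leave room for special leaves, for instance compact ones. The purpose of this paper is to determine the closures of all the leaves, for most divisors of large degree.

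Let $L$ be an ample line bundle on $X$, with a Hermitian metric of positive curvature. The $L^2$ product on $H^0(X,L^k)$ defines a Fubini--Study probability measure $\mu_k$ on the linear system $|L^k|$.

\begin{theorem}\label{main} There are sets $\cU_k\subset |L^k|$ of smooth divisors, open in the classical topology, such that $\mu_k(\cU_k)\to 1$ as $k\to\infty$ and the characteristic foliation of every $D\in\cU_k$ is minimal and uniquely ergodic. Both properties also hold for every sufficiently small deformation of such a triple $(X,\sigma,D)$.
\end{theorem}

No irreducibility is assumed, so $X$ may also be an abelian variety or a product. The theorem has two immediate consequences, of which the first is purely algebraic.

\begin{corollary}\label{verygeneral} For $k$ large enough and $D\in|L^k|$ very general, every leaf of $\cF$ is Zariski dense in $D$. In particular $\cF$ has no compact leaf, and the only coisotropic subvariety of $X$ contained in $D$ is $D$ itself.
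\end{corollary}

The last assertion is conjectured in \cite[Section 5]{Ab2} for all smooth ample divisors in irreducible hyperk\"ahler manifolds, and is proved there for subvarieties of codimension two in $X$. An affine analogue is due to Bernstein and Lunts \cite{BL}.

\begin{corollary}\label{simplyconnected} In every odd dimension $\geq 3$ there is a simply connected projective manifold with a non-singular holomorphic foliation by curves all of whose leaves are dense.
\end{corollary}

Open sets of minimal {\it singular} foliations on projective spaces were constructed by Loray and Rebelo \cite{LR}. Their method relies on contracting holonomy, which cannot occur when a transverse volume is preserved. Theorem \ref{main} also contrasts with real Hamiltonian dynamics: by \cite{FH}, the characteristic foliation of a compact smooth hypersurface in $\mathbb R^4$ is never minimal.

\begin{rem} Some smooth divisors have to be excluded. Suppose that $X$ has a symplectic involution whose fixed locus has a two-dimensional component $S$, and that $L$ is linearized. An example is the Hilbert square of a projective $K3$ surface with a Nikulin involution. For $k$ large and even, a general invariant section $s$ of $L^k$ has a smooth divisor $D$. Along $D\cap S$ the $\sigma$-dual of $ds$ is an invariant vector, so it is tangent to $S$. Hence $D\cap S$ is a union of compact leaves. We do not know whether, for a fixed large $k$, the non-minimal divisors have measure zero.
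\end{rem}

The proof of Theorem \ref{main} has three ingredients. The first is a finite set of affine symplectic maps, every small symplectic perturbation of which acts minimally and uniquely ergodically on a ball. A transversal carrying such holonomy maps will be called a {\it trap}. It is then enough to show that every leaf falls into a trap.

The second ingredient is the maximum principle. If the closure of a leaf is touched from outside by a ball of radius much larger than $k^{-1/2}$, then there is a long connected set along which the leaves are almost contained in hyperplanes. For a random divisor this is very unlikely. So all leaves come within distance $O(k^{-1/2})$ of a typical point of $X$.

This is not yet enough, since traps have the same size and might be avoided. The third ingredient is an approximation argument. It modifies the equation of $D$ on one side of a real hyperplane and hardly changes it on the other. The leaves are brought in from the unchanged side by the maximum principle, and on the modified side they are all led into traps. Such a configuration has positive probability at any given place, and one occurrence in $X$ suffices.

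Several ideas are borrowed. For the first step we use a Margulis function on pairs of points, as in \cite{BQ}, and then a contraction in a negative Sobolev space, as in the work of DeWitt and Dolgopyat \cite{DD}. The passage from positive dimension to equidistribution goes back to \cite{BFLM}; for diffeomorphisms see B\'enard and Zhang \cite{BZ}. These papers treat globally defined maps, whereas ours are only defined locally, so we give full proofs. Avoiding a jet condition of high codimension at scale $k^{-1/2}$ is in the spirit of \cite{Mo}. Producing a local model with positive probability is the barrier method of Nazarov and Sodin \cite{NS}, applied to projective hypersurfaces in \cite{GW} and \cite{G}.

Sections \ref{criterion}, \ref{construction} and \ref{holes} deal with the criterion, the approximation and the maximum principle respectively. The theorem is proved in section \ref{proof}, and the corollaries in the last section.

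\section{A criterion for minimality}\label{criterion}

\subsection{Perturbations of affine symplectic maps}

Let $V=\C^{2n-2}$, with its standard symplectic form $\sigma_V$, Euclidean norm and Lebesgue measure $\lambda$. Its real dimension is $d=4n-4$. We write $B(x,r)$ for open balls, and $B_r=B(0,r)$.

\begin{proposition}\label{robust} There are a finite set $\cS$ of affine symplectic transformations of $V$ and numbers $R_0>5$, $\eps_0>0$ with the following property. For each $a\in\cS$ let $g_a:B_{R_0}\to V$ be a holomorphic symplectic map with $|g_a-a|<\eps_0$. Call a subset of $B_4$, or a measure on $B_4$, invariant if it is preserved by the bijections $g_a:B_4\cap g_a^{-1}(B_4)\to B_4\cap g_a(B_4)$. Then

1. Every finite invariant measure is a multiple of $\lambda$ on $B_1$.

2. Every closed invariant subset of $B_4$ which meets $B_1$ contains $B_1$.
\end{proposition}

We first choose the linear parts. For a finite family $\cA$ of matrices, let $\cA^{\pm}$ be the disjoint union of $\cA$ and the family of its inverses, and let $\Av$ denote the average over $A\in\cA^{\pm}$. Define $t$ by $2t=d-\frac12$.

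\begin{lemma}\label{linear} For every $\theta>0$ there is a finite family $\cA$ in $Sp(V)$ such that, for all unit vectors $v$,
$$\Av\,|Av|^{-1/2}\leq\theta,\qquad \Av\,|(A^*)^{-1}v|^{-2t}\leq\theta,\qquad \min_{A\in\cA}|Av|\leq \tfrac14 .$$
\end{lemma}

\begin{proof} Write $V$ as the sum of the two standard Lagrangian subspaces, and put $\Delta(x,y)=(\kappa x,y/\kappa)$. Let $A=U'\Delta U$, with $U,U'$ independent and Haar distributed in the compact symplectic group, which is transitive on the unit sphere. The matrices $A$, $A^{-1}$ and $A^*$ have the same law. Given $0<s<d$, choose $\beta\in(\frac12,1)$ with $s\beta<d/2$. Then
$$|\Delta(x,y)|^{-s}\leq \kappa^{-s(2\beta-1)}|x|^{-s\beta}|y|^{-s(1-\beta)},$$
and the right-hand side is integrable on the unit sphere. So the mean of $|Av|^{-s}$ tends to $0$ as $\kappa\to\infty$. Fix a large $\kappa$, and replace the Haar measure by a sufficiently well equidistributed finite family of pairs $(U,U')$.
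\end{proof}

Fix a smooth function $\chi\geq0$ with integral $1$ which is positive exactly on $B_1$. We shall choose, in this order, a small $\theta\leq\frac1{12}$, a family $\cA$ as in the lemma, and small numbers $\hbar$ and $\delta$. Let $\cS$ consist of the maps $x\mapsto Ax+b$, with $A\in\cA$ and $b\in\delta\Z^d$, which send some point of $B_5$ into $B_5$. Finally we take $R_0$ large and $\eps_0$ small. Then the $g_a$ and their inverses are defined on $B_5$, and are as close as we wish to $a^{\pm1}$ in any $C^r$ norm.

Let $G$ be the family of all the $g_a$ and $g_a^{-1}$. It is the union of subfamilies $G_A$, $A\in\cA^\pm$. The elements of $G_A$ approximate maps $x\mapsto Ax+b$, where $b$ runs over a lattice of covolume $\delta^d$; the omitted values of $b$ contribute to none of the sums below. Put
$$W_A(x)=\delta^d\sum_{g\in G_A}\chi(gx),\qquad c=\frac{\delta^d}{|\cA^\pm|},\qquad W=\Av\, W_A=c\sum_{g\in G}\chi\circ g .$$
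For $\delta$ and then $\eps_0$ small, the following holds on $B_4$.

\medskip

(a) The Riemann sums $W_A$ are $C^d$-close to $1$; in particular $\frac12\leq W_A\leq2$.

(b) $\frac12|A(x-y)|\leq|gx-gy|\leq2|A(x-y)|$ for $g\in G_A$.

(c) For each $x$, at most $C\delta^{-d}$ elements of $G_A$ satisfy $gx\in B_2$ or $g^{-1}x\in B_2$, where $C$ depends only on $d$.

\medskip

The numbers $p_g(x)=c\chi(gx)/W(x)$ add up to $1$. By (a), (b) and Lemma \ref{linear},
\begin{equation}\label{margulis}
\sum_g p_g(x)\,|gx-gy|^{-1/2}\leq 4\sqrt2\,\theta\,|x-y|^{-1/2}\leq\tfrac12|x-y|^{-1/2}.
\end{equation}
We call a finite positive measure $u$ on $B_4$ {\it balanced} if
\begin{equation}\label{balanced}
Wu=c\sum_{g\in G}g_*(\chi u)\quad\text{on }B_4 .
\end{equation}
Since $G$ is symmetric, every invariant measure is balanced. In particular $\lambda$ is.

\subsection{Balanced measures have positive dimension}

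\begin{lemma}\label{energy} If $u$ is balanced, then $\iint\chi(x)|x-y|^{-1/2}\,du(x)\,du(y)<\infty$.
\end{lemma}

\begin{proof} We first show that $u$ has no atoms. Otherwise, let $\Sigma$ be the finite set of atoms of maximal mass. By \eqref{balanced}, $u(\{x\})=\sum p_g(x)u(\{gx\})$. So if $x\in\Sigma$ and $gx\in B_1$, then $gx\in\Sigma$. Using two neighbouring values of $b$, we find two distinct points of $\Sigma\cap B_1$ at distance at most $2\delta$. Let $x\neq y$ be a closest pair in $\Sigma\cap B_1$. Choose $A$ with $|A(x-y)|\leq\frac14|x-y|$, and $g\in G_A$ with $|gx|<\frac12$. By (b), $gx$ and $gy$ form a closer pair in $\Sigma\cap B_1$, a contradiction.

In the rest of the proof, constants may depend on $G$ and $u$. For $z\in B_1$ and $r$ small put
$$F(z)=u(B(z,r)),\qquad F_g(z)=u\{x\in B_2:\ gx\in B(z,r)\}.$$
Since $W$ and $\chi\circ g^{-1}$ are Lipschitz, \eqref{balanced} gives
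$$WF\leq c\sum_g(\chi\circ g^{-1})F_g+Cr\Big(F+\sum_g F_g\Big).$$
As $c\sum\chi\circ g^{-1}=W$, the Cauchy--Schwarz inequality yields
$$WF^2\leq c\sum_g(\chi\circ g^{-1})F_g^2+Cr\Big(F^2+\sum_g F_g^2\Big).$$
Let $\omega$ be the non-increasing function defined by
$$\lambda(B(x,r)\cap B(y,r))=\omega(|x-y|/r)\,\lambda(B_r).$$
Multiply the last inequality by $\chi(z)/\lambda(B_r)$, integrate in $z$, and write the squares as double integrals against $du(x)\,du(y)$. In the Lipschitz factors we may replace $z$ by $x$ on the left, and by $gx$ on the right, at the cost of $O(r)$. With $dm=\chi(x)W(x)\,du(x)\,du(y)$, we obtain
$$\int\omega\Big(\frac{|x-y|}r\Big)dm\leq\int\sum_gp_g(x)\,\omega\Big(\frac{|gx-gy|}r\Big)dm+C\min(r,1).$$
After increasing $C$, this holds for all $r>0$.

Now replace $r$ by $r/a^2$ and integrate over $0<a<1$. The error term becomes $O(\sqrt r)$, and $\omega(\ell/r)$ becomes $\Phi(\sqrt{r/\ell})$, where
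$$\Phi(v)=\int_0^1\omega(a^2/v^2)\,da=v\int_0^{1/v}\omega(a^2)\,da .$$
The first expression shows that $\Phi$ is non-decreasing and at most $1$. The second shows that it is concave, being of the form $v\Psi(1/v)$ with $\Psi$ concave. By Jensen's inequality and \eqref{margulis}, the function $J(r)=\int\Phi(\sqrt{r/|x-y|})\,dm$ therefore satisfies
$$J(r)\leq J(r/4)+C\sqrt r .$$
Since $u$ has no atoms, $J(r)\to0$ as $r\to0$. Iterating, we get $J(r)\leq2C\sqrt r$. Finally, $r^{-1/2}\Phi(\sqrt{r/\ell})$ increases to a positive multiple of $\ell^{-1/2}$ as $r\to0$, and the lemma follows by monotone convergence.
\end{proof}

\subsection{Uniqueness of balanced measures}

\begin{lemma}\label{liouville} Every balanced measure $u$ is a multiple of $\lambda$ on $B_1$.
\end{lemma}

\begin{proof} Choose the constant $\kappa$ so that $v=\chi\cdot(u-\kappa\lambda)$ has total mass zero. By \eqref{balanced}, $v=\chi W^{-1}c\sum g_*v$. We equip the Sobolev space $H^s(V)$ with the norm
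$$\|f\|_s^2=\int|\hat f(\xi)|^2(1+\hbar^2|\xi|^2)^s\,d\xi .$$
The Fourier transform of $|x|^{-1/2}$ is a multiple of $|\xi|^{-2t}$, so $v\in H^{-t}$ by Lemma \ref{energy}. We shall prove that $\|v\|_{-t}\leq\frac12\|v\|_{-t}$, whence $v=0$.

Fix a cut-off function $\chi_1$, equal to $1$ on $B_1$ and supported in $B_2$. For a test function $\phi$ we have $\langle v,\phi\rangle=\Av\langle A_*v,R_A\phi\rangle$, where
$$(R_A\phi)(Ax)=\chi_1(x)\,\delta^d\sum_{g\in G_A}(\chi W^{-1}\phi)(gx).$$
By (c) and the Cauchy--Schwarz inequality,
$$|(R_A\phi)(Ax)|^2\leq C\delta^d\sum_{g\in G_A}\mathbf 1_{B_2}(x)\mathbf 1_{B_1}(gx)|\phi(gx)|^2 .$$
Integrate, recall that $A$ and $g$ preserve $\lambda$, and apply (c) again. This shows that $R_A$ is bounded on $L^2$ by a constant independent of $\theta$ and $\cA$.

A derivative of order $j\leq d$ of $R_A\phi$ is a sum of expressions of the same shape. The maps $gA^{-1}$ are close to translations, so the terms containing $j$-th derivatives of $\phi$ have coefficients bounded independently of $\cA$. The other terms have coefficients bounded in terms of $\cA$ alone, and they gain a factor $\hbar$ in the norm $\|\cdot\|_d$. So for $\hbar$ small in terms of $\cA$, the operator $R_A$ is also bounded on $H^d$ independently of $\cA$. By interpolation,
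$$\|R_A\phi\|_t\leq C_0\|\phi\|_t ,$$
where $C_0$ depends only on $d$, $\chi$ and $\chi_1$.

Write $v=v'+v''$, where $\hat v'$ is the restriction of $\hat v$ to $\{|\xi|\leq1/\hbar\}$. By Lemma \ref{linear},
$$\Av\|A_*v''\|_{-t}^2=\int_{|\xi|>1/\hbar}|\hat v(\xi)|^2\,\Av\big(1+\hbar^2|(A^*)^{-1}\xi|^2\big)^{-t}d\xi\leq2^t\theta\,\|v\|_{-t}^2 .$$
We choose $\theta$ so that $C_0(2^t\theta)^{1/2}\leq\frac14$. The contribution of $v''$ to $\langle v,\phi\rangle$ is then at most $\frac14\|v\|_{-t}\|\phi\|_t$.

The contribution of $v'$ is
$$\int(\chi W^{-1}\phi)(y)\Big(c\sum_{g\in G}(\chi_1v')(g^{-1}y)\Big)d\lambda(y).$$
Here $v'$ is a function of $C^1$ norm at most $C(\hbar)\|v\|_{-t}$. The inner Riemann sum thus differs from $\int\chi_1v'\,d\lambda$ by an arbitrarily small multiple of $\|v\|_{-t}$, once $\delta$ and $\eps_0$ are small. Moreover $\langle v,\chi_1\rangle=0$, so
$$\Big|\int\chi_1v'\,d\lambda\Big|^2=|\langle v'',\chi_1\rangle|^2\leq\|v\|_{-t}^2\int_{|\xi|>1/\hbar}|\hat\chi_1|^2(1+\hbar^2|\xi|^2)^t\,d\xi ,$$
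and the last integral tends to $0$ with $\hbar$. Hence the contribution of $v'$ can also be made at most $\frac14\|v\|_{-t}\|\phi\|_t$. None of these choices depends on $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{robust}] The first assertion follows from Lemma \ref{liouville}. Let $M$ be closed and invariant, and suppose that it meets $B_1$. On the compact set $M\cap\bar B_1$, consider the Markov chain which jumps from $x$ to $gx$ with probability $p_g(x)$. Its transition operator preserves continuous functions, so it has a stationary probability measure $\nu$. This means that $\nu=\chi\, c\sum g_*(\nu/W)$. Put $u=W^{-1}c\sum g_*(\nu/W)$ on $B_4$. Then $\chi u=\nu/W$, so $u$ is balanced. By Lemma \ref{liouville}, $\nu$ is a positive multiple of $\chi W\lambda$, and therefore $M\supset B_1$.
\end{proof}

\subsection{Traps}

From now on $\cS$, $R_0$ and $\eps_0$ are fixed. Let $D$ be a smooth hypersurface in a holomorphic symplectic manifold of dimension $2n$. A {\it trap} is a transversal $T\subset D$ to $\cF$, identified with a ball of $V$ containing $\bar B_{R_0}$, such that

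\medskip

-- the form $\sigma|_T$ is a constant multiple of $\sigma_V$;

-- for each $a\in\cS$ there is a holonomy map $g_a$ from a neighbourhood of $\bar B_{R_0}$ to $T$, with $|g_a-a|<\eps_0$ on $\bar B_{R_0}$.

\medskip

\noindent The {\it core} of the trap is the ball $B_1\subset T$.

\begin{corollary}\label{trapped} Suppose that $D$ is compact and connected, and that every leaf meets the core of some trap. Then $\cF$ is minimal and uniquely ergodic. The hypothesis is preserved by small deformations of $(X,\sigma,D)$.
\end{corollary}

\begin{proof} The union of the leaves meeting a given core is open, and these open sets $O_i$ cover $D$. By Proposition \ref{robust}, a closed invariant set which meets $O_i$ contains it. So closed invariant sets are open, and $\cF$ is minimal. In the same way, an invariant transverse measure is a constant multiple of the Liouville measure on each $O_i$, and the constants agree because $D$ is connected.

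By compactness, finitely many traps suffice, and every point is joined to a compact part of a core by a leafwise path of bounded length. Transversals, Darboux coordinates on them and holonomy along given paths all deform continuously with $(X,\sigma,D)$. This gives the last assertion.
\end{proof}

\section{Construction of traps}\label{construction}

We work in $\C^{2n}=\C\times\C\times V$, with coordinates $z=(\tau,w,\zeta)$ and the form $d\tau\wedge dw+\sigma_V$. For a holomorphic function $f$ we put $D_f=\{f=0\}$, and we define the Hamiltonian field $\xi_f$ by $\iota_{\xi_f}\sigma=-df$. The leaves of $D_f$ are the orbits of $\xi_f$ in $D_f\cap\{df\neq0\}$. We say that $D_f$ is smooth if $df$ does not vanish on it. Where $\partial_wf\neq0$, the hypersurface is a graph $w=H(\tau,\zeta)$, and the leaves are the solutions of
\begin{equation}\label{ode}
d\zeta/d\tau=\xi_{H(\tau,\cdot)}(\zeta).
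\end{equation}

Let $Q$ be a positive definite Hermitian form on $\C^{2n}$. The {\it Fock space} consists of the entire functions with $\int|f|^2e^{-Q}<\infty$. Let $\Pi$ be the half-space $\{\re\tau<0\}$. Neighbourhoods of functions are always taken for the topology of uniform convergence on compact sets.

\begin{proposition}\label{funnel} Let $f_0$ be an entire function such that $D_{f_0}$ is smooth and has no leaf contained in $\Pi$. Let $K\subset\Pi$ be compact, and let $\eps>0$. Then there are a function $\psi$ in the Fock space, with $|\psi|\leq\eps e^{Q/2}$ on $\Pi$, and an open neighbourhood $\cN$ of $f_0+\psi$, such that for $f\in\cN$ every point of $D_f\cap K$ lies on a leaf which meets the core of a trap.
\end{proposition}

The neighbourhood $\cN$ will be defined by uniform closeness on one large ball, and $f$ need only be defined there.

\begin{proof} Equation \eqref{ode} involves no derivative of $f$ with respect to $\tau$. So let $E\subset\C$ be any closed set, and let $S$ be a continuous function on $E\times\C\times V$ which is holomorphic in $(w,\zeta)$. A {\it lift} of a piecewise smooth path in $E$ is a path above it in $\{S=0,\ \partial_wS\neq0\}$ which satisfies \eqref{ode}. By the Cauchy estimates in $(w,\zeta)$ and Gronwall's lemma, lifts persist and vary continuously when the initial point and $S$ are perturbed, the latter uniformly on compact sets. If $S$ is the restriction of a holomorphic function $f$, lifts are paths in the leaves of $D_f$. We shall construct a suitable pair $(E,S)$ and then approximate $S$.

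\medskip

{\bf First step: reaching the boundary of $\Pi$.} Let $x\in D_{f_0}\cap K$, and let $\cL$ be its leaf. Since $\cL\not\subset\Pi$, the function $\tau$ is not constant on $\cL$, and the boundary of the component of $x$ in $\cL\cap\Pi$ contains an arc. Choose on this arc a point $x'=(\tau',w',\zeta')$ where $d\tau|_{\cL}\neq0$, that is, where $\kappa=\partial_wf_0(x')\neq0$. Join $x$ to $x'$ by a path in $\cL$ which lies in $\Pi$ except for its end.

For $\tau_1$ on the imaginary axis, consider the following homotopy from $f_0(\tau_1,w,\zeta)$ to the function $w$. First go linearly to $\kappa(w-w')$. Then follow $\kappa_s(w-(1-s)w')$ for $0\leq s\leq1$, where $\kappa_s$ is a path from $\kappa$ to $1$ in $\C^*$. When $\tau_1=\tau'$ and $\zeta=\zeta'$, these functions of $w$ have a simple zero which moves continuously from $w'$ to $0$. Hence there are $\rho\in(0,\frac12)$ and an interval $I$ around $\tau'$ in the imaginary axis such that this family of simple zeros persists for $\tau_1\in I$ and $|\zeta-\zeta'|\leq2\rho$.

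Shrink $I$ and choose a small neighbourhood $U$ of $x$. Then, for $f$ close to $f_0$ on a large compact subset of $\bar\Pi$ and for $\tau_1\in I$, every leaf of $D_f$ through $U$ reaches $\{\tau=\tau_1\}$ near $x'$, at a point with $|\zeta-\zeta'|<\rho/2$. Indeed, a short final part of our path is a lift, and the rest lies in the open set $\Pi$, where $\xi_f$ is close to $\xi_{f_0}$.

Cover $D_{f_0}\cap K$ by finitely many such sets $U_i$, with data $\zeta'_i$, $\rho_i$, $I_i$. They also cover $D_f\cap K$ for $f$ close to $f_0$ on $K$. Choose pairwise distinct points $\tau_i\in I_i$.

\medskip

{\bf Second step: the pair $(E,S)$.} We start with the half-plane $\re\tau\leq0$, over which we put $S=f_0$. To each $\tau_i$ we attach the horizontal segment from $\tau_i$ to $b_i=\tau_i+\ell$, and over it we let $S$ run through the above homotopy. The right-hand side of \eqref{ode} is bounded independently of $\ell$. So for $\ell$ small, the lifts which start at the points reached in the first step end at points $(b_i,0,\zeta)$ with $|\zeta-\zeta_i'|<\rho_i$. Over $b_i$ we have $S=w$.

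Let $\cS$ act on $V$ through the coordinate $\zeta-\zeta'_i$. The affine symplectic group is connected, so there are finitely many polynomials $h(\zeta)$ of degree at most two such that each element of $\cS$ is a composition of the maps $\exp(2\pi\sqrt{-1}\,\xi_h)$. For each such $h$ we attach to $b_i$ a short segment going to the right, and at its far end a small closed disc. We arrange that there are no other intersections between the pieces. Over the disc, with centre $e$, we put
$$S=(\tau-e)w-h(\zeta).$$
Over the segment, parametrized by $s\in[0,1]$, we put $S=\kappa'_sw-s\,h(\zeta)$, where the path $\kappa'_s$ in $\C^*$ is chosen to make $S$ continuous. This defines $E$ and $S$.

Consider the loop at $b_i$ which goes along this segment, around the disc and back. Along it $H$ is always a multiple of $h$, and on the circle $H=h/(\tau-e)$. The contributions of the segment cancel, so lifting the loop gives the map $\exp(2\pi\sqrt{-1}\,\xi_h)$. Thus every element of $\cS$ is obtained by lifting a loop at $b_i$.

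Now let $f$ be holomorphic and close enough to $S$ on a large compact subset of $E\times\C\times V$. Then $D_f\cap\{\tau=b_i\}$ contains a graph near $w=0$ over a large ball, and with the coordinate $\zeta-\zeta'_i$ this graph is a trap. Every leaf through $D_f\cap U_i$ meets its core.

\medskip

{\bf Third step: approximation.} It remains to find $\psi$ close to $S-f_0$ on that compact set and small on $\Pi$. The function $S-f_0$ vanishes for $\re\tau\leq0$. Truncating its Taylor series in $(w,\zeta)$, we may replace it by a finite sum $\sum S_\alpha(\tau)(w,\zeta)^\alpha$. Each $S_\alpha$ is continuous on $E$, holomorphic in its interior, and zero on the half-plane.

Choose a real number $a$ with $\re\tau\leq a-1$ on $E$. The function $(a-\tau)^{-1}$ maps $E\cup\{\infty\}$ onto a compact set with connected complement, because the pieces attached at different $\tau_i$ are disjoint. By Mergelyan's theorem, $S_\alpha$ is a uniform limit on $E$ of polynomials in $(a-\tau)^{-1}$. In turn, $(a-\tau)^{-1}$ is the uniform limit on $E$ of the entire functions $(1-e^{N(\tau-a)})/(a-\tau)$ as $N\to\infty$. So $S_\alpha$ can be approximated, uniformly on all of $E$, by an entire function $\psi_\alpha$ of exponential type. The function $\psi=\sum\psi_\alpha(\tau)(w,\zeta)^\alpha$ lies in the Fock space, and it has the required properties when the approximations are good enough.
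\end{proof}

\section{Holes in the closure of a leaf}\label{holes}

\subsection{Flat points}

Let $f$ be holomorphic on an open subset of $\C^{2n}$, and let $\eta>0$. We say that $x\in D_f$ is {\it $\eta$-flat} in either of the following cases: $df(x)=0$; or there is a complex linear form $a$ of norm one such that $\re a(z-x)\leq\eta$ for every $z$ which can be joined to $x$ by a leafwise path inside $B(x,1)$. This notion is unchanged when $f$ is multiplied by a unit.

Flatness is a closed condition. Indeed, suppose that $f_i\to f$, $x_i\to x$ and $df(x)\neq0$. Then every leafwise path from $x$ is a limit of leafwise paths from $x_i$, so $x$ is $\eta$-flat if the $x_i$ are.

By a {\it continuum} we mean a compact connected set.

\begin{lemma}\label{touch} Let $D_f$ be smooth, and let $M\subset D_f$ be a closed union of leaves. Suppose that an open ball of radius $R$ is disjoint from $M$ and has a point $x\in M$ on its boundary. Assume that $\rho=\sqrt{\eta R}\geq3$ and that $f$ is defined on $B(x,2\rho)$. Then $\bar B(x,\rho)$ contains a continuum of $\eta$-flat points of diameter at least $\rho$.
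\end{lemma}

\begin{proof} Since $M$ avoids the ball, there is a linear form $a$ of norm one with $\re a(z-x)\leq|z-x|^2/2R$ on $M$. Let
$$Z=\{y\in M\cap\bar B(x,\rho):\ \re a(y-x)\geq0\}.$$
For $y\in Z$ and $z\in M\cap B(y,1)$ we have $\re a(z-y)\leq(\rho+1)^2/2R\leq\eta$. So all points of $Z$ are $\eta$-flat.

It remains to show that the component of $x$ in $Z$ reaches the sphere of radius $\rho$. If it does not, then $x$ has an open neighbourhood $U$, relatively compact in $B(x,\rho)$, whose boundary misses $Z$. For small $\eps>0$, the function $\re a(z-x)+\eps|z-x|^2$ is negative on $M\cap\partial U$ and vanishes at $x$. Its maximum on $M\cap\bar U$ is therefore attained inside $U$. This is impossible, since it is strictly subharmonic on the leaves.
\end{proof}

\subsection{A condition on jets}

In the space of jets of order $4n$ of functions at a point $x$, let $\cZ$ be the following algebraic subset: $f(x)=0$, and the derivatives $v_1,\dots,v_{4n}$ at time $0$ of the orbit of $\xi_f$ through $x$ do not span $\C^{2n}$.

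The codimension of $\cZ$ is at least $2n+1$. This is clear for the part where $df(x)=0$. Elsewhere $v_1\neq0$, and $v_i$ is the $\sigma$-dual of $-D^if(v_1,\dots,v_1,\cdot)$ plus terms involving only lower derivatives of $f$. So the map sending a jet to $(v_1,\dots,v_{4n})$ is a submersion there. The $2n\times4n$ matrices of non-maximal rank have codimension $2n+1$, which proves the claim.

Given $\Lambda,\eps>0$, we call a holomorphic function on $B(y,3)$ {\it good} if it is bounded by $\Lambda$ and its jet at every point of $B(y,1)$ is at distance at least $\eps$ from $\cZ$.

\begin{lemma}\label{good} Given $\Lambda$ and $\eps$, there is $\eta\in(0,1)$ with the following property. If $f$ is good and $|\tilde f-f|\leq\eta$ on $B(y,3)$, then $D_{\tilde f}$ has no $\eta$-flat point in $B(y,1)$.
\end{lemma}

\begin{proof} Otherwise, by Montel's theorem, we obtain in the limit a function $f$ and a point $x\in D_f$ which is $\eta$-flat for all $\eta>0$, while the jet of $f$ at $x$ is not in $\cZ$. Then $df(x)\neq0$, and for some $a\neq0$ the function $\re a$ has a local maximum at $x$ along the leaf. So $a$ is constant on the leaf and kills all the $v_i$, a contradiction.
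\end{proof}

\subsection{Random sections}\label{random}

We multiply the volume form of $X$ by $k^{2n}$, and we let $s$ be a standard complex Gaussian vector of $H^0(X,L^k)$ for the resulting $L^2$ product. Its divisor has law $\mu_k$, and is almost surely smooth for $k$ large.

Take a Darboux chart over which $L$ is trivial, with metric $e^{-\varphi}$. We work in a fixed compact part of it, and we use the {\it rescaled coordinates} $z$, equal to $\sqrt k$ times the Darboux coordinates. In these coordinates the characteristic foliation is the one of the previous sections. For each point $y$, write
$$k\varphi(z/\sqrt k)=2\re P_y(z)+Q_y(z-y)+O(k^{-1/2}|z-y|^3),$$
with $P_y$ a holomorphic polynomial of degree at most two and $Q_y$ a positive Hermitian form. Put $f_y=se^{-P_y}$. This is a local equation of $D$, and at bounded distance from $y$ its modulus is uniformly comparable to the pointwise norm $|s|$.

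We also use the {\it Bargmann--Fock model}. This is the random entire function $f=\sum\gamma_ie_i$, where $(e_i)$ is an orthonormal basis of the Fock space of a form $Q$ and the $\gamma_i$ are independent standard complex Gaussians. Here we write $Q(z)=2\re P_y(z)+Q(z-y)$ and $f_y=fe^{-P_y}$.

Fix a lattice in $\C^{2n}$ such that the unit balls centred at its points cover $\C^{2n}$. A lattice point $y$ is {\it bad} if $f_y$ is not good on $B(y,3)$. The {\it bad set} is the union of the balls $B(y,1)$ with $y$ bad. By Lemma \ref{good}, it contains all the $\eta$-flat points.

\begin{lemma}\label{percolation} Take $\Lambda$ large enough, and then $\eps$ small enough. There is $C$ such that, for all large $k$ and all $\rho$, the probability that the bad set contains a continuum of diameter at least $\rho$ meeting a given unit ball is at most $Ce^{-\rho}$. The same holds in the Bargmann--Fock model.
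\end{lemma}

\begin{proof} The proof is the same in both cases. Let $y_1,\dots,y_q$ be lattice points at mutual distances at least $l$, and let $x_i\in B(y_i,1)$. If $l$ is a large enough constant, the linear map which sends $s$ to the jets of the $f_{y_i}$ at the $x_i$ has a right inverse whose norm is bounded independently of $q$, $k$ and the points. This is the usual interpolation argument. One cuts off the prescribed Taylor polynomials at distance between $1$ and $2$ from the $x_i$, and solves the $\bar\partial$-equation by H\"ormander's theorem, with the additional weight
$$(6n+1)\sum_i\vartheta(|z-x_i|/l)\log(|z-x_i|^2/l^2).$$
Here $\vartheta$ is a cut-off function, equal to $1$ near $0$ and supported in $[0,\frac14]$. This weight is non-positive, has complex Hessian at least $-C/l^2$, is bounded on the support of the datum, and forces the correction to have zero jets at the $x_i$. It follows that the covariance of the $q$ jets is bounded below by a constant. So their joint density is at most $C^q$.

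We claim that the probability that $y_1,\dots,y_q$ are all bad is at most $p^q$, where $p$ can be made arbitrarily small. There are two cases.

\medskip

{\bf First case: $\sup|f_{y_i}|>\Lambda$ for at least half of the indices.} By the mean value inequality, the Hermitian form $N(s)=\sum_i\int_{B(y_i,4)}|s|^2$ is then at least $\Lambda^2q/C$. Its eigenvalues lie in $[0,1]$, because the balls are disjoint. Its trace is at most $Cq$, because the mean value inequality also bounds the Bergman kernel on the diagonal. So the expectation of $e^{N(s)/2}$ is at most $e^{Cq}$, and this case has probability at most $\exp(Cq-\Lambda^2q/2C)$.

\medskip

{\bf Second case: $\sup|f_{y_i}|\leq\Lambda$ for $q'=\lceil q/2\rceil$ of the indices.} Fix in each $B(y_i,1)$ an $\eps$-net of at most $C\eps^{-4n}$ points. For each of the $q'$ indices, the Cauchy estimates give a point $x_i$ of the net at which the jet has norm at most $C(\Lambda)$ and lies within $C(\Lambda)\eps$ of $\cZ$. The real codimension of $\cZ$ is at least $4n+2$, so such jets form a set of volume at most $C(\Lambda)\eps^{4n+2}$. By the bound on the joint density, this case has probability at most $2^q(C(\Lambda)\eps^2)^{q'}$.

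\medskip

The claim follows by choosing $\Lambda$ and then $\eps$. Now a continuum as in the lemma gives a chain of $\lceil\rho/2\rceil$ distinct bad lattice points, with steps of length at most $2$. Taking only $\lceil\rho/4\rceil$ points, we may assume that the chain starts within distance $1$ of the given ball. There are at most $C^{\rho+1}$ such chains, and each contains at least $\rho/C$ points at mutual distances at least $l$. The probability is thus at most $C^{\rho+1}p^{\rho/C}$, with $C$ independent of $\Lambda$ and $\eps$. It suffices to take $p$ small.
\end{proof}

\section{Divisors of large degree}\label{proof}

We now prove Theorem \ref{main}. Let $\cU_k$ be the set of smooth $D\in|L^k|$ on which every leaf meets the core of a trap. An ample divisor is connected, so by Corollary \ref{trapped} we only have to show that $\mu_k(\cU_k)\to1$.

Cover $X$ by finitely many Darboux coordinate balls $U_\alpha$, each chart being defined on a ball five times larger. Let $Q$ be the form $Q_y$ at the centre of $U_1$, which we take as origin. We fix $\Lambda,\eps$ as in Lemma \ref{percolation}, for all these charts and for the Bargmann--Fock model of $Q$, and then $\eta$ as in Lemma \ref{good}.

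We use two standard facts. The first is the Cameron--Martin theorem: translation by an element of the Fock space preserves the null sets of the Bargmann--Fock model. The second is the scaling limit of random sections. Let $y_1,\dots,y_q$ be a fixed number of points, in the rescaled coordinates of $U_1$, with $|y_i|=o(\sqrt k)$ and mutual distances tending to infinity. Then the functions $f_{y_i}(y_i+\cdot)$ converge jointly in law, uniformly on each ball, to $q$ independent copies of the Bargmann--Fock model (for a suitable normalization of the volume of $\C^{2n}$). For Gaussian holomorphic functions this is a statement about covariances, and it follows from the near-diagonal asymptotics and off-diagonal decay of the Bergman kernel (\cite{BSZ}, \cite[Chapter 4]{MM}).

\subsection{An event of positive probability}

For $r>0$ put $c_r=(-r,0,0)$ and $K_r=\bar B(c_r,r/4)$. For an integer $j$, let $\cE_j$ be the set of functions $f$ for which $\bar B(c_j,j/2)$ contains a continuum of $\eta$-flat points of diameter at least $\frac12\sqrt{\eta j}$. This set is closed, because flatness is closed and a Hausdorff limit of continua is a continuum. By Lemma \ref{touch}, the following holds for all large $r$ and smooth $D_f$.

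\medskip

$(*)$ If a closed union of leaves meets $K_r$ but not its interior, then $f\in\cE_{\lfloor r\rfloor}$.

\begin{lemma}\label{event} There are an integer $j_0$, such that $(*)$ holds for $r\geq j_0$, and an open set of functions $\cN$, with the following properties.

1. For $f\in\cN$, every point of $D_f\cap K_{j_0}$ lies on a leaf which meets the core of a trap.

2. The Bargmann--Fock model lies in $\cN\setminus\bigcup_{j\geq j_0}\cE_j$ with probability $p_0>0$.
\end{lemma}

\begin{proof} Let $\cG$ be the event that, for every $j\geq j_0$, the bad set contains no continuum of diameter at least $\frac12\sqrt{\eta j}$ inside $B(0,3j)$. By Lemma \ref{percolation}, $\cG$ has positive probability for $j_0$ large. We take $j_0\geq10$.

The Fock space contains the constants, so $D_f$ is almost surely smooth by Sard's theorem. We can therefore choose $f_0\in\cG$, with $D_{f_0}$ smooth, such that every neighbourhood of $f_0$ meets $\cG$ in a set of positive probability.

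No leaf of $D_{f_0}$ is contained in $\Pi$. Otherwise, let $M$ be its closure. The largest ball centred at $(j,0,0)$ and disjoint from $M$ has radius between $j$ and $j+O(1)$. For $j$ large, Lemma \ref{touch} then gives a continuum of $\eta$-flat points in $B(0,3j)$ of diameter at least $\sqrt{\eta j}$. This contradicts $f_0\in\cG$.

So we may apply Proposition \ref{funnel} to $f_0$ and $K=K_{j_0}$. We obtain $\psi$ and $\cN$, and the first assertion holds. We can take $\psi$ so small on $\Pi$ that $|\psi e^{-P_y}|\leq\eta$ on every ball $B(y,3)\subset\Pi$. By Lemma \ref{good}, for $j\geq j_0$ the $\eta$-flat points of $f+\psi$ in $\bar B(c_j,j/2)$ then lie in the bad set of $f$. Hence, for all $f\in\cG$ close to $f_0$, the function $f+\psi$ lies in $\cN$ and in none of the $\cE_j$ with $j\geq j_0$. The second assertion follows by the Cameron--Martin theorem.
\end{proof}

\subsection{Density at a fixed scale}

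\begin{lemma}\label{coarse} Fix $\gamma>0$. With probability tending to $1$, the closure of every leaf of $D$ meets every ball of radius $\gamma$ contained in one of the $U_\alpha$, in the unscaled coordinates.
\end{lemma}

\begin{proof} We may assume $\gamma$ so small that every non-empty intersection $U_\alpha\cap U_\beta$ contains such a ball for each of the two charts. Let $M$ be the closure of a leaf. Suppose that $M$ meets $U_\alpha$ but misses a ball of radius $\gamma$ in $U_\alpha$, and enlarge this ball until it touches $M$. Lemma \ref{touch}, applied in the rescaled coordinates, gives a continuum of $\eta$-flat points of diameter at least $(\eta\gamma)^{1/2}k^{1/4}$. By Lemma \ref{percolation}, the probability that such a continuum exists in one of the charts is at most $Ck^{2n}\exp(-(\eta\gamma)^{1/2}k^{1/4})$. Outside this event, if $M$ meets $U_\alpha$ then it meets all the balls in $U_\alpha$. We conclude by the connectedness of $X$.
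\end{proof}

\subsection{End of the proof}

Fix integers $q$ and $j_1>j_0$. In the rescaled coordinates of $U_1$, put $y_i=(0,ik^{1/4},0)$ and $F_i=f_{y_i}(y_i+\cdot)$ for $i=1,\dots,q$. Let $r_k$ be half of the rescaled radius of $U_1$. Consider the following three events.

\medskip

(i) For some $i$, the function $F_i$ lies in $\cN\setminus\bigcup_{j_0\leq j\leq j_1}\cE_j$.

(ii) No $F_i$ lies in any $\cE_j$ with $j_1<j\leq r_k$.

(iii) $D$ is smooth, and the closure of every leaf meets each of the balls $y_i+K_{r_k}$.

\medskip

The condition on $F_i$ in (i) is open and involves only a fixed ball. By Lemma \ref{event} and the scaling limit, (i) fails with probability at most $(1-p_0)^q+o(1)$ as $k\to\infty$. By Lemma \ref{percolation}, (ii) fails with probability at most
$$Cq\sum_{j>j_1}j^{4n}e^{-\sqrt{\eta j}/2}.$$
By Lemma \ref{coarse}, (iii) fails with probability $o(1)$. Note that $p_0$ does not depend on $j_1$. So by choosing $q$, then $j_1$, then $k$ large, we can make the three events hold together with probability as close to $1$ as we like.

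Suppose that they hold. Take $i$ as in (i), and move the origin to $y_i$. Let $\cL$ be any leaf of $D$, and let $M$ be its closure. By (iii), there is a smallest $r\in[j_0,r_k]$ such that $M$ meets $K_r$. If $r>j_0$, then $M$ misses the interior of $K_r$. By $(*)$ this gives $F_i\in\cE_{\lfloor r\rfloor}$, contrary to (i) and (ii). Hence $M$ meets $K_{j_0}$.

Since $F_i\in\cN$, the set $M$ meets the union of the leaves passing through the core of some trap. This union is open, so $\cL$ meets it too, and therefore $\cL$ passes through that core. Thus $D\in\cU_k$, and Theorem \ref{main} is proved. $\square$

\section{Application to invariant subvarieties}

\begin{proof}[Proof of Corollary \ref{verygeneral}] Take $k$ such that $\mu_k(\cU_k)>0$. Consider the smooth divisors $D\in|L^k|$ which contain a non-empty proper closed subscheme, with a given Hilbert polynomial, whose ideal is preserved by $\cF$. They form a constructible set, being the image of a constructible subset of the relative Hilbert scheme. This set is disjoint from $\cU_k$, so it is not Zariski dense. There are countably many Hilbert polynomials, so a very general $D$ has no proper invariant subvariety.

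The Zariski closure of a leaf is invariant, and hence equals $D$. If $Z\subset D$ is coisotropic in $X$, then at its smooth points $\cF=T_D^\perp\subset T_Z^\perp\subset T_Z$. So $Z$ is invariant, and $Z=D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simplyconnected}] Let $X$ be the Hilbert scheme of $n\geq2$ points on a projective $K3$ surface, and take $D\in\cU_k$. It has dimension $2n-1$, it is simply connected by the Lefschetz hyperplane theorem, and its characteristic foliation is minimal.
\end{proof}

\begin{thebibliography}{BFLM}

\bibitem[Ab1]{Ab1} R. Abugaliev, {\it Characteristic foliation on vertical hypersurfaces on holomorphic symplectic manifolds with Lagrangian fibration}, arXiv:1909.07260.

\bibitem[Ab2]{Ab2} R. Abugaliev, {\it Characteristic foliation on hypersurfaces with positive Beauville--Bogomolov--Fujiki square}, arXiv:2102.02799.

\bibitem[AC]{AC} E. Amerik, F. Campana, {\it Characteristic foliation on non-uniruled smooth divisors on hyperk\"ahler manifolds}, arXiv:1405.0539.

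\bibitem[AG]{AG} E. Amerik, L. Guseva, {\it On the characteristic foliation on a smooth hypersurface in a holomorphic symplectic fourfold}, arXiv:1611.00416.

\bibitem[AH]{AH} F. Anella, D. Huybrechts, {\it Characteristic foliations -- a survey}, arXiv:2201.07624.

\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, {\it Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, {\it Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BL]{BL} J. Bernstein, V. Lunts, {\it On non-holonomic irreducible $D$-modules}, Invent. Math. 94 (1988).

\bibitem[BSZ]{BSZ} P. Bleher, B. Shiffman, S. Zelditch, {\it Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. 142 (2000).

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, {\it Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

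\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, {\it Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem[EM]{EM} P. Engel, M. Mauri, {\it Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem[FH]{FH} J. Fish, H. Hofer, {\it Feral curves and minimal sets}, Ann. of Math. 197 (2023).

\bibitem[G]{G} D. Gayet, {\it Systoles and Lagrangians of random complex algebraic hypersurfaces}, arXiv:1909.09023.

\bibitem[GW]{GW} D. Gayet, J.-Y. Welschinger, {\it Lower estimates for the expected Betti numbers of random real hypersurfaces}, arXiv:1303.3035.

\bibitem[HV]{HV} J.-M. Hwang, E. Viehweg, {\it Characteristic foliation on a hypersurface of general type in a projective symplectic manifold}, Compos. Math. 146 (2010).

\bibitem[LR]{LR} F. Loray, J. Rebelo, {\it Minimal, rigid foliations by curves on $\mathbb{CP}^n$}, J. Eur. Math. Soc. 5 (2003).

\bibitem[MM]{MM} X. Ma, G. Marinescu, {\it Holomorphic Morse inequalities and Bergman kernels}, Progress in Math. 254, Birkh\"auser, 2007.

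\bibitem[Mo]{Mo} J.-P. Mohsen, {\it Construction of negatively curved complete intersections}, Duke Math. J. 171 (2022).

\bibitem[NS]{NS} F. Nazarov, M. Sodin, {\it On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).

\end{thebibliography}

\end{document}
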